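\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pg}{\mathcal{P}_g}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Hyp}{\mathbb{H}^2}

\begin{document}

\title{The Thurston spine is not contractible in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston proposed that the set $\Pg$ of genus $g$ hyperbolic surfaces with filling systoles is an equivariant deformation retract of the Teichm\"uller space $\T_g$. We show that this is false for every sufficiently large $g$. The set $\Pg$ is not contractible, and its total mod $2$ Betti number tends to infinity with $g$. We also construct Teichm\"uller curves whose intersection with the Thurston spine is not contractible.
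\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{systole} of a closed hyperbolic surface is a closed geodesic of least length. This length is a topological Morse function on the Teichm\"uller space $\T_g$ \cite{Sch99,Akr03}, which makes systoles a natural tool for studying the topology of moduli space. A set of closed geodesics \emph{fills} if every component of its complement is a disk. The \emph{Thurston spine} $\Pg\subseteq\T_g$ is the set of surfaces whose systoles fill.

In \cite{Thu86}, Thurston sketched an argument that $\Pg$ is a deformation retract of $\T_g$, equivariantly for the mapping class group $\Mod_g$. Ji \cite{Ji14} and Fortier Bourque \cite{FB22} pointed out a gap in that argument. The assertion is quoted as a theorem in some papers, such as \cite{Irm22,Mat23}, and is regarded as open in others. Following \cite{GW25}, we call it \emph{Thurston's conjecture}. Previous work gives a retract of codimension $2$ \cite{Ji14}, local properties of $\Pg$ \cite{Irm25}, lower bounds for its dimension \cite{FB20,FB22,Mat23}, and a complete description in genus $2$ \cite{ACIS26}. The analogous set defined by a homological condition on the systoles need not contain a spine \cite{FB23}.

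The work closest to ours is that of Gao and Wang \cite{GW25}. They tested the conjecture on a Teichm\"uller curve $V_g\subseteq\T_g$ of surfaces with a rotation of order $g+1$. They proved that $V_g\cap\Pg$ is a trivalent tree onto which $V_g$ retracts equivariantly, as the conjecture predicts. We consider the whole of $\T_g$, and show that the conjecture fails in all but finitely many genera.

\begin{theorem}[= Theorem \ref{thm:main}]\label{thm:intro}
For every $N\ge 1$ and all sufficiently large $g$,
\[
 \dim \check H^{*}(\Pg;\F)>N .
\]
\end{theorem}

Here $\check H^*$ is the total \v Cech cohomology, whose dimension may be infinite. It agrees with singular cohomology because $\Pg$ can be triangulated \cite{Loj64}, but we do not need this.

\begin{corollary}[= Corollary \ref{cor:conj}]
For all sufficiently large $g$, the Thurston spine $\Pg$ is not contractible. In particular it is not a retract of $\T_g$, equivariantly or otherwise.
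\end{corollary}

The conjecture can also fail on a single Teichm\"uller curve, even on a lift of the curve of Gao and Wang.

\begin{theorem}[= Theorem \ref{thm:curve}]\label{thm:curveintro}
For every $h\ge 12$ there is a finite regular cover of the surface of genus $h$, of some genus $g$, with the following property. The lift $V\subseteq\T_g$ of $V_h$ is a Teichm\"uller curve, it is the fixed set of a finite subgroup of $\Mod_g$, and $V\cap\Pg$ is not contractible.
\end{theorem}

An equivariant retraction restricts to every fixed set. So Theorem \ref{thm:curveintro} gives a second disproof of the conjecture, for infinitely many $g$. Its proof is short and does not use Section \ref{sec:family}.

We do not compute how large $g$ must be in Theorem \ref{thm:intro}, and the small genera remain open. Nor do we decide whether some proper subset of $\Pg$ is an equivariant deformation retract of $\T_g$.

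The proof of Theorem \ref{thm:intro} takes place in the fixed set of a group $G\cong(\Z/2)^3$ generated by reflections. This set is the space of right-angled $(g+3)$-gons whose sides are coloured with three colours. By Smith theory, it is enough to find loops in its intersection with $\Pg$ that are independent in mod $2$ homology. There are two main ingredients.

The first is a classification of systoles (Proposition \ref{prop:chord}). Every systole comes from the common perpendicular of two sides of the polygon, so filling becomes a combinatorial condition. Right-angled polygons and Coxeter groups were used to produce filling systoles in \cite{Sch99,FB20,IM23}. Our argument combines symmetry with the fact that two systoles meet at most once, as is done in \cite{GW25}.

The second is a two-parameter family of long thin polygons (Proposition \ref{prop:family}). One parameter $\lambda$ controls the systole length, and the other, $\sigma\ge0$, lengthens one side. Each polygon has a short common perpendicular, or \emph{neck}, near each end. The left neck always gives a systole, and the right neck is longer by an amount $E(\lambda,\sigma)$. Where $E\ge0$, the systoles fill exactly when $\sigma=0$ or $E=0$. We choose the colouring so that $E(\lambda,0)$ changes sign many times. The boundary of a region $\{E>0,\ \sigma>0\}$ is then a loop in $\Pg$. Near a point of this loop, the fixed set of $G$ meets $\Pg$ in nothing but an arc, so the loop is essential there.

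Section \ref{sec:basic} constructs the surfaces. Section \ref{sec:family} proves Proposition \ref{prop:family}, and Section \ref{sec:systoles} proves Proposition \ref{prop:chord}. The theorems are proved in Section \ref{sec:spine}.

\section{Basic construction}\label{sec:basic}

In this section we associate a surface to a coloured polygon, describe some geodesics on it, and recall the form of Smith theory that we use.

\subsection{Coloured polygons}
Let $P\subseteq\Hyp$ be a compact right-angled $m$-gon, $m\geq5$, with sides indexed by $\Z/m$. Let $r_i$ be the reflection in side $i$, and let $W$ be the group generated by the $r_i$. A \emph{colouring} is a homomorphism $\phi$ from $W$ onto a Coxeter group $\overline W$ that sends each $r_i$ to a standard generator, and sends adjacent sides to different generators. Its kernel preserves orientation and is torsion-free. Hence
\[
 \Sigma(P)=\Hyp/\ker\phi
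\]
is an oriented hyperbolic surface, tiled by the polygons $wP$ with $w\in\overline W$. This is the usual construction of manifolds from colourings; see for example \cite{Dav08,KMT13}.

A \emph{$3$-colouring} is a colouring with $\overline W=G=(\Z/2)^3$. In that case $\Sigma(P)$ has eight tiles and Euler characteristic $8(1-m/4)$, so its genus is
\begin{equation}\label{eq:genus}
 g=m-3 .
\end{equation}

\subsection{Chords}
For two distinct non-adjacent sides $i,j$, the \emph{chord} $[i,j]$ is their common perpendicular in $P$. We denote its length by $d_{ij}$. Side $i$ is itself the chord $[i-1,i+1]$. Two chords \emph{cross} if their four indices are distinct and interleaved in $\Z/m$. Distinct chords intersect if and only if they cross. In particular, side $i$ crosses exactly the chords that end on it.

The chord $[i,j]$ lies on the axis of $r_ir_j$. The $W$-translates of this axis are pairwise disjoint, and we call their images in a quotient surface the \emph{lifts} of the chord. If $m_{ij}$ is the order of $\phi(r_ir_j)$, each lift in $\Sigma(P)$ has length
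\begin{equation}\label{eq:weight}
 2m_{ij}d_{ij}.
\end{equation}
For a $3$-colouring this is $2d_{ij}$ if the sides $i,j$ have the same colour, and $4d_{ij}$ otherwise.

\subsection{Fixed sets and Smith theory}
A $3$-colouring embeds $G$ in the extended mapping class group, which acts on $\T_g$ and preserves $\Pg$. The fixed set $\T_g^G$ is the Teichm\"uller space of the quotient orbifold \cite{MS75}. Thus $P\mapsto\Sigma(P)$ identifies the space of right-angled $m$-gons with labelled sides with $\T_g^G$.

We use the following inequality of Smith and Floyd. The case of an involution is in \cite[Chapter III, \S7]{Bre72}, and the general case follows by induction.

\begin{theorem}\label{thm:smith}
If a finite $2$-group $K$ acts on a finite-dimensional metrizable space $Z$, then $\dim\check H^*(Z^K;\F)\le\dim\check H^*(Z;\F)$.
\end{theorem}

\section{A family of polygons}\label{sec:family}

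For $\lambda\ge2$ define $s=s(\lambda)>0$ and $a=a(\lambda)$ by
\[
 \cosh 2s=\lambda+1+\lambda^{-1},\qquad a=\frac{\sqrt{\lambda^2+1}}{\lambda-1}.
\]
At $\lambda=2$ we have $\cosh s=3/2$, $\cosh 2s=7/2$ and $a=\sqrt5$.

We label the sides of an $m$-gon in cyclic order as
\[
 X_0,X_1,\dots,X_n,Y_{n'},\dots,Y_1,Y_0,\qquad m=n+n'+2.
\]
We call $X_0,Y_0,X_n,Y_{n'}$ the \emph{end sides}. The chord $[X_1,Y_1]$ is the \emph{left neck}, and $[X_{n-1},Y_{n'-1}]$ is the \emph{right neck}. The main result of this section is the following.

\begin{proposition}\label{prop:family}
Let $N\ge1$. For every sufficiently large $m$ there are a $3$-colouring, a side $X_*$ among $X_2,\dots,X_{n-2}$, numbers $\sigma_0>0$ and $2<\mu_0<\dots<\mu_{2N}$, and a smooth family of right-angled $m$-gons
\[
 P(\lambda,\sigma),\qquad \lambda\in[\mu_0,\mu_{2N}],\quad\sigma\in[0,\sigma_0],
\]
with the following properties.
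\begin{enumerate}
\item Each end side is longer than $s$, and its two neighbours have different colours. The side $X_*$ has length $2s+\sigma$, and its neighbours have the same colour. Every other side has length $2s$ if its neighbours have the same colour, and length $s$ if they do not.
\item Each neck joins two sides of the same colour. The left neck has length $2s$. Every chord that is neither a side nor a neck is longer than $2s$.
\item Write the length of the right neck as $2s+E(\lambda,\sigma)$. Then $\partial_\sigma E<0$ and $E(\lambda,\sigma_0)<0$. Moreover $E(\mu_i,0)$ is positive for odd $i$ and negative for even $i$.
\item Let $i$ be odd. Suppose that a polygon sufficiently close to $P(\mu_i,0)$ has, for some $\lambda$, the same lengths as $P(\lambda,0)$ for the left neck and for all sides other than the end sides. Then it equals $P(\lambda,0)$.
\end{enumerate}
\end{proposition}

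We build the sides $X_j$ and the sides $Y_j$ as two separate chains, and then join the chains at both ends.

\subsection{Chains}
We work in the upper half-plane and identify a side with the closed half-plane beyond it. Suppose that $m$ half-planes are given in cyclic order, that consecutive ones are orthogonal, and that all other pairs are at positive distance. Then they cut out a compact right-angled $m$-gon, whose chord lengths are the distances between the half-planes.

Consider two half-disks with radii $r,r'$ whose centres on $\mathbb R$ are $\ell$ apart. They are orthogonal when $\ell^2=r^2+r'^2$. If $u=\ell/(r+r')>1$, their distance $d$ satisfies
\begin{equation}\label{eq:dist}
 \cosh d=\frac{\ell^2-r^2-r'^2}{2rr'}=1+\frac{(r+r')^2}{2rr'}(u^2-1)\ge 2u^2-1 .
\end{equation}

Let $H$ be the half-disk with centre $a$ and radius $1$. It is orthogonal to $\lambda H$, and for $j\geq2$
\begin{equation}\label{eq:regular}
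 \cosh d(H,\lambda^jH)=(a^2-1)\frac{\lambda^j+\lambda^{-j}}2-a^2 .
\end{equation}
This distance equals $2s$ for $j=2$ and is larger for $j\ge3$. Put
\[
 A=\begin{pmatrix}\lambda^{1/2}&0\\0&\lambda^{-1/2}\end{pmatrix},\qquad
 D(t)=\cosh\frac t2\begin{pmatrix}1&0\\0&1\end{pmatrix}+\sinh\frac t2\begin{pmatrix}a&1-a^2\\1&-a\end{pmatrix}.
\]
Thus $D(t)$ is the translation by $t$ along $\partial H$, towards $a+1$.

Given $t_0=0$ and $t_1,\dots,t_{n-1}>-2s$, a \emph{chain} with these data is a sequence
\[
 H_j=g_jH\quad(0\le j\le n),\qquad g_j\in\mathrm{SL}_2(\mathbb R),\quad g_{j+1}=g_jD(t_j)A .
\]
Consecutive half-planes are orthogonal. For $0<j<n$ the side on $\partial H_j$ has length $2s+t_j$, and these lengths determine the chain up to isometry. A side with $t_j=-s$ is called a \emph{switch}, and we write $S=D(-s)$.

The inversion $\iota(z)=(a^2-1)/\bar z$ preserves $H$ and conjugates $A$ and $D(t)$ to their inverses. Hence a chain read backwards is the mirror image of a chain.

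\begin{lemma}\label{lem:switch}
If $\lambda>2$, then $0<S_{11}<1$. If moreover $\lambda$ is close to $2$, then
\[
 d\bigl(\lambda^{-i}H,\,D(t)\lambda^jH\bigr)>2s\qquad\text{for all } t\ge-s,\quad i,j\ge1,\quad i+j\ge3 .
\]
\end{lemma}

\begin{proof}
Define $t_*>0$ by $\coth(t_*/2)=a$, so that $D(-t_*)_{11}=0$. With $v=\lambda+\lambda^{-1}$ we have $\cosh t_*=v-1$ and $\cosh^2s=(v+2)/2$. Hence
\[
 \cosh^2t_*-\cosh^2s=v(v-5/2),
\]
which is positive for $\lambda>2$. So $s<t_*$, and $S_{11}=\cosh\frac s2-a\sinh\frac s2$ lies in $(0,1)$.

By the formulae for right-angled pentagons and hexagons \cite[Chapter 2]{Bus92}, the distance in the lemma increases with $t$. It therefore suffices to take $t=-t_*$. The reflection $D(-t_*)\iota$ preserves $H$, fixes $0$, and sends $\lambda^{-j}H$ to $D(-t_*)\lambda^jH$. After conjugation by $\iota$ it becomes the reflection in the line $\operatorname{Re}z=a$. The two half-planes then become $\lambda^iH$ and the mirror image of $\lambda^jH$ in that line. So \eqref{eq:dist} applies with
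\[
 r=\lambda^i,\qquad r'=\lambda^j,\qquad u=a\Bigl(1-\frac2{r+r'}\Bigr).
\]
Let $\lambda=2$. For $\{i,j\}=\{1,2\}$ we get $\cosh d=15/4$. For $i+j\ge4$ we have $r+r'\ge8$, so $\cosh d\ge37/8$. Both numbers exceed $7/2$, and the two estimates persist for $\lambda$ near $2$.
\end{proof}

\subsection{Tips}
A superscript $-$ denotes the mirror image in the imaginary axis. For $\theta>0$ and $\beta\in\mathbb R$, let $T(\theta,\beta)$ be the configuration of half-disks
\[
 \lambda^iH\quad(i\ge0),\qquad \beta+\theta\lambda^jH^-\quad(j\ge0).
\]
The two half-disks with $i=j=0$ are orthogonal when $\beta$ equals
\[
 \beta(\theta)=a(1+\theta)-\sqrt{1+\theta^2}.
\]
We call $T(\theta,\beta(\theta))$ a \emph{tip}. In a tip, let $\nu_{ij}(\theta)$ be the distance from the $i$th half-disk of the first family to the $j$th of the second. The tips for $\theta$ and $1/\theta$ are isometric, with the two families exchanged. By \eqref{eq:dist},
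\begin{equation}\label{eq:neck}
 \cosh\nu_{11}(\theta)=1+\frac{2w+1+2\sqrt{(\lambda^2+1)w(w+1)}}{\lambda^2},\qquad w=\frac{\theta+\theta^{-1}}2 .
\end{equation}
In particular $\nu_{11}'(\theta)$ is positive for $\theta>1$ and negative for $\theta<1$.

\begin{lemma}\label{lem:tip}
There is $\epsilon_0>0$ such that the following holds for all $\lambda$ close to $2$. There is a unique $\theta_*=\theta_*(\lambda)>e^{\epsilon_0}$ with $\nu_{11}(\theta_*)=2s$. If $\theta$ is within a factor $e^{\epsilon_0}$ of $\theta_*$ or of $1/\theta_*$, then
\[
 \nu_{10},\nu_{01}>s,\qquad \nu_{ij}>2s\quad\text{for } i+j\ge2,\ (i,j)\ne(1,1).
\]
\end{lemma}

\begin{proof}
Let $\lambda=2$. The equation $\nu_{11}=2s$ gives $16w^2+56w-81=0$, so $w=(\sqrt{130}-7)/4$. Hence $1.55<\theta_*<1.56$ and $\beta(\theta_*)<3.88$. We apply \eqref{eq:dist} with
\[
 r=2^i,\qquad r'=2^j\theta_*,\qquad u=\sqrt5-\frac{\beta(\theta_*)}{r+r'}.
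\]
If $i+j=1$, then $r+r'>3.55$ and $u>1.14$, so $\cosh\nu_{ij}>1.59>3/2$. If $i+j\ge2$ and $(i,j)\ne(1,1)$, then $r+r'>5.55$ and $u>1.53$, so $\cosh\nu_{ij}>3.68>7/2$. These two estimates persist under small changes of $\lambda$ and $\theta$. The case of $1/\theta_*$ follows by symmetry.
\end{proof}

From now on we fix a compact interval $J\subseteq(2,\infty)$ and an interior point $\lambda_*\in J$. We take $J$ so close to $2$ that Lemmas \ref{lem:switch} and \ref{lem:tip} apply on $J$, and that $a>2.1$ and $\cosh s<1.6$ there.

\subsection{Sparse chains}
Given $\sigma_0\in(0,1]$, a chain is \emph{$k$-sparse} if each $t_j$ lies in $\{-s\}\cup[0,\sigma_0]$, and any two indices with $t_j\ne0$ differ by at least $k$. Put
\[
 \xi_-=g_0(0),\qquad \xi_+=g_n(\infty),\qquad \alpha_j=g_j^{-1}(\xi_-),\qquad \omega_j=1/g_j^{-1}(\xi_+).
\]
Note that $\alpha_0=\omega_n=0$. If $\xi_-=0$ and $\xi_+=\infty$, then
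\begin{equation}\label{eq:normal}
 g_j(z)=c_j\,\frac{z-\alpha_j}{1-\omega_jz}
\end{equation}
for some numbers $c_j$. If also $c_0=1$, we say that the chain is \emph{normalized}.

\begin{lemma}\label{lem:sparse}
There are $\sigma_0$, $k_0$ and $C$ such that, for $\lambda\in J$, every $k_0$-sparse chain can be normalized and then satisfies the following.
\begin{enumerate}
\item $H_j$ is a half-disk over a subinterval of $[c_j/C,\,Cc_j]$, at distance more than $\arccosh2$ from the imaginary axis. Moreover $c_{j+i}\ge C^{-1}\lambda^{i/2}c_j>0$ for $i\ge0$.
\item $d(H_i,H_j)>2s$ whenever $|i-j|\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a $k$-sparse chain with $k$ large. All implied constants depend only on $J$. With $D=D(t_j)$ we have
\[
 \alpha_{j+1}=\frac1\lambda\cdot\frac{D_{22}\alpha_j-D_{12}}{D_{11}-D_{21}\alpha_j},\qquad
 \omega_j=\frac{\lambda D_{21}+D_{22}\omega_{j+1}}{\lambda D_{11}+D_{12}\omega_{j+1}} .
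\]
When $t_j=0$, both recursions are division by $\lambda$. By Lemma \ref{lem:switch}, $D_{11}$ is bounded below by a positive constant. Induction, upwards for $\alpha$ and downwards for $\omega$, shows that all $\alpha_j,\omega_j$ are $O(1)$, and that $\alpha_j,\omega_{j+1}=O(2^{-k})$ whenever $t_j\ne0$. It follows that $\alpha_j\omega_j=O(2^{-k})$ for every $j$. In particular $\xi_-\ne\xi_+$, so we can normalize, and then $c_j>0$.

The entries $-D_{12}$ and $D_{21}$ have the sign of $t_j$. So a switch produces negative values of $\alpha$ and $\omega$, and for every $j$
\[
 \alpha_j,\ \omega_j\le\eta,\qquad\text{where }\eta=O(\sigma_0+2^{-k}).
\]
By \eqref{eq:normal}, the endpoints of $H_j$ are $c_j(a\pm1-\alpha_j)/(1-\omega_j(a\pm1))$. For small $\eta$ they are positive and comparable to $c_j$, and their ratio is at most $\frac{a+1}{a-1}+O(\eta)$. Hence the distance $\rho$ from $H_j$ to the imaginary axis satisfies $\cosh\rho\ge a-O(\eta)>2$.

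Compare the upper left entries in $g_{j+1}=g_jDA$. This gives $c_{j+1}/c_j=\lambda$ if $t_j=0$, and $c_{j+1}/c_j=\lambda D_{11}^2(1+O(2^{-k}))$ otherwise. For large $k$ this proves (1), with $C$ independent of $k$.

By (1) there is $i_0$, depending only on $J$, such that $d(H_i,H_j)>2s$ when $|i-j|\ge i_0$. Take $k_0>i_0$. If $3\le|i-j|<i_0$, at most one index between $i$ and $j$ has $t\ne0$. So (2) follows from \eqref{eq:regular} and Lemma \ref{lem:switch}.
\end{proof}

We decrease $\sigma_0$ so that $2\log D(\sigma_0)_{11}<\epsilon_0/2$ on $J$, and put
\[
 \epsilon_1=\min_{\lambda\in J}\,2\log D(\sigma_0)_{11}>0 .
\]
We also put $\kappa=-S_{12}S_{21}/S_{11}^2>0$, and increase $k_0$ so that $\kappa\lambda^{-k_0}<1$ on $J$.

\subsection{The offset of two chains}\label{sub:offset}
We now choose two normalized chains, with $n+1$ and $n'+1$ half-planes. Primes refer to the second chain. Let $k\ge k_0$ and $p_1,\dots,p_{2N}$ be integers, to be fixed in Lemma \ref{lem:tune}. All sides have $t=0$, except those in the following \emph{blocks}.
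\begin{itemize}
\item For each $j$ there are $|p_j|$ pairs of switches, the indices in a pair differing by $jk$. They lie on the first chain if $p_j>0$, and on the second if $p_j<0$.
\item There is one side $X_*$ on the first chain with $t=\sigma\in[0,\sigma_0]$.
\item There are some single switches, at least two of them on the first chain.
\end{itemize}
Let $q,q'$ be the total numbers of switches on the two chains. We choose $n,n'$ and the numbers of single switches so that $n+n'+2=m$ and
\begin{equation}\label{eq:parity}
 (n-n',\,q-q')=\begin{cases}(2,0)&\text{if $m$ is even},\\(1,-1)&\text{if $m$ is odd}.\end{cases}
\end{equation}
The list of blocks is to depend only on the parity of $m$. We space the blocks so that their distances from each other, and from the ends of their chains, tend to infinity with $m$. Both chains are then $k_0$-sparse for large $m$.

We write $o(1)$ for a function of $(\lambda,\sigma)$ that tends to $0$ uniformly, together with its $\sigma$-derivative, as $m\to\infty$. Put $c=c_n$ and $c'=c'_{n'}$. The ratio $c/c'$ measures the offset between the two chains.

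\begin{lemma}\label{lem:offset}
The quantities $\omega_0,\alpha_n,\omega_0',\alpha'_{n'},1/c'$ are $o(1)$, and $\log(c/c')=\Delta(\lambda,\sigma)+o(1)$, where
\begin{align*}
 \Delta(\lambda,\sigma)&=\Delta_0(\lambda)+2\sum_{j=1}^{2N}p_j\log(1-\kappa\lambda^{-jk})+2\log D(\sigma)_{11},\\
 \Delta_0(\lambda)&=(n-n')\log\lambda+2(q-q')\log S_{11}.
\end{align*}
\end{lemma}

\begin{proof}
Let $M=g_0^{-1}g_n$. By \eqref{eq:normal} we have $c=M_{11}^2$, $\omega_0=M_{21}/M_{11}$ and $\alpha_n=-M_{12}/M_{11}$. Write
\[
 M=A^{L_0}B_1A^{L_1}\cdots B_rA^{L_r},
\]
where each $B_i$ is the matrix $S$, $SA^{jk}S$ or $D(\sigma)$ of a block, and each $L_i\to\infty$. Since $A^L=\lambda^{L/2}\operatorname{diag}(1,\lambda^{-L})$,
\[
 \lambda^{-\sum L_i/2}M=\operatorname{diag}\Bigl(\prod_i(B_i)_{11},\,0\Bigr)+o(1).
\]
The same holds for the second chain. The lemma follows, because
\[
 (SA^{jk}S)_{11}=\lambda^{jk/2}S_{11}^2(1-\kappa\lambda^{-jk}).\qedhere
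\]
\end{proof}

The next lemma shows that the pairs of switches can be used to make the offset oscillate.

\begin{lemma}\label{lem:tune}
For each parity of $m$, we can choose $k,p_1,\dots,p_{2N}$ and points $\mu_0<\dots<\mu_{2N}$ of $J$ such that $|\Delta(\lambda,0)|<\epsilon_1$ on $[\mu_0,\mu_{2N}]$, and $\Delta(\mu_i,0)$ has sign $(-1)^i$.
\end{lemma}

\begin{proof}
By \eqref{eq:parity} and Lemma \ref{lem:switch}, $\Delta_0(\lambda_*)>0$. Choose distinct points $y_1,\dots,y_{2N}$ in $(1-\eta,1+\eta)$, and let
\[
 Q(y)=\Delta_0(\lambda_*)\prod_{i=1}^{2N}\Bigl(1-\frac y{y_i}\Bigr)=\Delta_0(\lambda_*)+\sum_{j=1}^{2N}Q_jy^j .
\]
For small $\eta$ we have $|Q|<\epsilon_1$ on $[1-\eta,1+\eta]$. On this interval $Q$ is positive at both ends and changes sign $2N$ times.

Let $p_j$ be an integer nearest to $-Q_j\lambda_*^{jk}/(2\kappa(\lambda_*))$, and substitute $\lambda=\lambda_*y^{-1/k}$. As $k\to\infty$ we have, uniformly for $|y-1|\le\eta$,
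\[
 \lambda\to\lambda_*,\qquad 2p_j\log(1-\kappa\lambda^{-jk})\to Q_jy^j .
\]
Hence $\Delta(\lambda,0)\to Q(y)$ uniformly, and any sufficiently large $k$ will do.
\end{proof}

Fix these data and put $I=[\mu_0,\mu_{2N}]$. On $I\times[0,\sigma_0]$ we then have
\begin{equation}\label{eq:Delta}
 |\Delta|<\epsilon_0,\qquad \partial_\sigma\Delta>0,\qquad \Delta(\lambda,\sigma_0)>0 .
\end{equation}

\subsection{The colouring}
The first chain will give the sides $X_j$, and the second the sides $Y_j$. Let $Z$ be the set consisting of the switches and the four end sides.

\begin{lemma}\label{lem:colour}
After moving two single switches by at most one place each, there is a $3$-colouring in which the sides whose neighbours have different colours are exactly those in $Z$. Each neck joins two sides of the same colour.
\end{lemma}

\begin{proof}
Take the colours in $\Z/3$, and let $e_i=\pm1$ be the increment of the colour from side $i$ to side $i+1$. We require $e_i=e_{i-1}$ for $i\in Z$, and $e_i=-e_{i-1}$ otherwise. Such signs exist, because $m-|Z|=m-4-q-q'$ is even by \eqref{eq:parity}. They define a colouring if $3$ divides
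\[
 \sum_ie_i=\frac12\sum_i(e_{i-1}+e_i)=\sum_{i\in Z}e_i .
\]
Moving a single switch by one place reverses its term in the last sum and changes no other term. Two such terms can add up to any of $-2,0,2$, so we can make the sum divisible by $3$.

The three increments from one end of a neck to the other, through two end sides, are equal. Hence the two ends of the neck have the same colour, and all three colours occur.
\end{proof}

These moves do not change $\Delta$.

\subsection{Closing the polygon}

\begin{proof}[Proof of Proposition \ref{prop:family}]
Let $X_i=H_i$ be the first chain. Let $Y_j=\Phi\bigl((H_j')^-\bigr)$, where $H'_j$ is the second chain and
\[
 \Phi(z)=\beta+\frac{\theta z}{1+\delta z/c'} .
\]
The parameters $(\theta,\beta,\delta)$ are local coordinates on $\mathrm{PSL}_2(\mathbb R)$. We determine them by the three equations
\begin{equation}\label{eq:three}
 X_0\perp Y_0,\qquad d(X_1,Y_1)=2s,\qquad X_n\perp Y_{n'} .
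\end{equation}

\emph{Step 1: the two ends.} Let $m\to\infty$. For bounded $i$ we have $H_i=g_0(\lambda^iH)$ with $g_0(z)=z/(1-\omega_0z)$, and likewise for the second chain. By Lemma \ref{lem:offset}, the half-planes $X_i,Y_j$ with bounded indices converge to $T(\theta,\beta)$.

At the right end, use the coordinate $\zeta=\iota(z/c)$ for the first chain, and $\zeta'=\iota(z/c')$ for the mirrored second chain. Since $g_n(z)=c(z-\alpha_n)$, the half-plane $X_{n-i}$ converges to $\lambda^iH$ in the coordinate $\zeta$. The second chain behaves in the same way. With $b=a^2-1$, the map $\Phi$ becomes
\[
 \zeta=\frac{c}{\theta c'}\cdot\frac{\zeta'+b\delta}{1+\beta(\zeta'+b\delta)/(\theta bc')} .
\]
So the half-planes $X_{n-i},Y_{n'-j}$ converge to $T(\theta',\beta')$, where $\theta'=e^{\Delta}/\theta$ and $\beta'=b\theta'\delta$.

\emph{Step 2: solving the equations.} The equations \eqref{eq:three} depend smoothly on $(\theta,\beta,\delta)$, on $\lambda$, on $\log(c/c')$, and on the five $o(1)$ quantities of Lemma \ref{lem:offset}. In the limit they have the solution given by
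\[
 \beta=\beta(\theta),\qquad\theta=\theta_*(\lambda),\qquad\beta'=\beta(\theta').
\]
This solution is nondegenerate. Indeed, the first equation has nonzero derivative in $\beta$. Along its solutions the second has nonzero derivative in $\theta$, by \eqref{eq:neck}. Only the third involves $\delta$, and it has nonzero derivative in $\delta$.

By the implicit function theorem, for large $m$ the equations have a nondegenerate solution, smooth in $(\lambda,\sigma)\in I\times[0,\sigma_0]$, that differs from the limit solution by $o(1)$. By \eqref{eq:Delta}, Lemma \ref{lem:tip} applies to the limiting tips at both ends. Moreover
\[
 d(X_{n-1},Y_{n'-1})-2s=\nu_{11}(e^\Delta/\theta_*)-\nu_{11}(1/\theta_*)+o(1).
\]
Since $e^\Delta/\theta_*<1$, the main term has the sign of $-\Delta$ and has negative derivative in $\Delta$. Now \eqref{eq:Delta} and Lemma \ref{lem:tune} give (3) for large $m$.

\emph{Step 3: the other distances.} Distances within one chain are controlled by Lemma \ref{lem:sparse}(2). It remains to consider $d(X_i,Y_j)$. The parameters $\theta^{\pm1},\beta,\delta$ are bounded independently of $m$.

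Suppose that $j_0\le j\le n'-j_0$. By Lemma \ref{lem:sparse}(1), both $c_j'$ and $c'/c'_j$ are at least $C^{-1}\lambda^{j_0/2}$. Hence $\Phi(z)/(\theta z)$ is close to $1$ on $(H'_j)^-$ if $j_0$ is large. So we can fix $j_0$, independent of $m$, such that every such $Y_j$ lies to the left of the imaginary axis at distance more than $\arccosh1.6>s$. Every $X_i$ lies to the right of the axis at distance more than $s$. Thus $d(X_i,Y_j)>2s$.

Suppose that $j<j_0$. Then $Y_j$ lies in a fixed half-disk centred at $0$. By Lemma \ref{lem:sparse}(1) there is $i_1$, independent of $m$, such that $d(X_i,Y_j)>2s$ for $i\ge i_1$. The finitely many pairs with $i<i_1$ and $j<j_0$ converge to the corresponding pairs of a tip. So for large $m$ they satisfy the inequalities of Lemma \ref{lem:tip}. The case $j>n'-j_0$ is the same in the coordinate $\zeta$.

All non-consecutive half-planes are therefore at positive distance, and they cut out a right-angled polygon $P(\lambda,\sigma)$. The estimates above and Lemma \ref{lem:colour} give (1) and (2).

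\emph{Step 4: local uniqueness.} A polygon as in (4) consists of the two chains with parameters $(\lambda,0)$, where $\lambda$ is close to $\mu_i$. Their relative position is close to the one in $P(\mu_i,0)$ and satisfies \eqref{eq:three}. The solution found in Step 2 is nondegenerate, hence locally unique. This proves (4).
\end{proof}

\section{Classification of systoles}\label{sec:systoles}

The main result of this section holds for an arbitrary colouring, including one with $\overline W$ infinite.

\begin{proposition}\label{prop:chord}
Every systole of $\Sigma(P)$ is a lift of a chord. Thus the systoles are the lifts of the chords that minimize $m_{ij}d_{ij}$.
\end{proposition}

We call these chords \emph{systolic}.

\begin{proof}
The surface $\Sigma(P)$ covers a compact orbifold, so it has no cusps and its set of geodesic lengths is discrete. As usual, a systole is simple, and two distinct systoles meet at most once. For the second fact, suppose that they meet at two points. Joining the shorter arcs between these points gives an essential loop with a corner. Its length is at most that of a systole, and it can be shortened, which is impossible.

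Let a systole $\gamma$ cross a line of the tiling transversally at $x$. Let $r\in\overline W$ be the reflection in that line. The \emph{wall} of $r$ is the union of the edges of the tiling whose reflection is $r$. It is a disjoint union of geodesics. It separates the tiles $wP$ with $l(rw)>l(w)$ from those with $l(rw)<l(w)$, where $l$ is the word length in $\overline W$ \cite{Dav08}. Hence $\gamma$ meets the wall at a second point.

Both points are fixed by $r$, so they lie on both systoles $\gamma$ and $r\gamma$. Therefore $r\gamma=\gamma$. As $\gamma$ is simple, it is orthogonal to the wall at $x$.

So every transverse crossing of $\gamma$ with a line of the tiling is orthogonal. Such crossings exist because the tiles are compact. The segment of $\gamma$ between two consecutive crossings is a common perpendicular of two sides of a tile, that is, a chord. The second statement follows from \eqref{eq:weight}.
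\end{proof}

\begin{lemma}\label{lem:fill}
Let $\Gamma\subseteq W$ be torsion-free, orientation-preserving and of finite index. The lifts of a set $\C$ of chords fill $\Hyp/\Gamma$ if and only if every chord of $P$ crosses some member of $\C$.
\end{lemma}

\begin{proof}
Suppose that some chord crosses no member of $\C$. A lift of it is a closed geodesic that meets no lift of $\C$ transversally, so the lifts of $\C$ do not fill.

Conversely, suppose that every chord crosses a member of $\C$. Let $R$ be a component of $P\smallsetminus\bigcup\C$. A chord that crosses $[i,j]$ either is one of the sides $i,j$, or separates these two sides. So $R$ does not meet two non-adjacent sides, and the reflections in the sides that it meets generate a finite group. The orbit of $R$ under this group is a component of the complement of the lifts of $\C$ in $\Hyp$. This component is bounded and convex, so its stabilizer in $\Gamma$ is trivial and it projects to a disk.
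\end{proof}

We now apply these results to the polygons of Proposition \ref{prop:family}.

\begin{lemma}\label{lem:family}
Suppose that $E(\lambda,\sigma)\ge0$, and that $\sigma=0$ or $E(\lambda,\sigma)=0$. Then $\Sigma(P(\lambda,\sigma))\in\Pg$. If $\sigma=0$ and $E(\lambda,0)>0$, the systolic chords are the left neck and all sides other than the end sides, and the lifts of no proper subset of them fill.
\end{lemma}

\begin{proof}
By \eqref{eq:weight} and Proposition \ref{prop:family}(1),(2), every lift of a chord has length at least $4s$. Equality holds exactly for the following chords:
\begin{itemize}
\item the left neck, and the right neck if $E=0$;
\item the side $X_*$ if $\sigma=0$;
\item every other side that is not an end side.
\end{itemize}
By Proposition \ref{prop:chord}, these are the systolic chords.

Consider a chord that crosses no systolic side. If $\sigma=0$, it joins a left end side to a right end side, so it crosses the left neck. If $E=0$, it joins two of the three sets $\{X_0,Y_0\}$, $\{X_*\}$, $\{X_n,Y_{n'}\}$, so it crosses one of the necks. In both cases the systoles fill, by Lemma \ref{lem:fill}.

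Now let $\sigma=0$ and $E>0$. The only systolic chord that crosses $[X_0,X_n]$ is the left neck. For $0<j<n$, the only one that crosses $[X_j,Y_{n'}]$ is the side $X_j$. For $0<j<n'$, the only one that crosses $[Y_j,X_n]$ is the side $Y_j$. By Lemma \ref{lem:fill}, no systolic chord can be omitted.
\end{proof}

\section{Thurston spine}\label{sec:spine}

We first find loops in the part of $\Pg$ fixed by $G$, and deduce the main theorem. We then turn to Teichm\"uller curves.

\subsection{Loops in the fixed set}
Let $G$ act on $\T_g$ through the colouring of Proposition \ref{prop:family}, where $g=m-3$. Write $\Pg^G=\Pg\cap\T_g^G$.

\begin{proposition}\label{prop:loops}
$\dim\check H^1(\Pg^G;\F)\ge N$.
\end{proposition}

\begin{proof}
The side lengths of $P(\lambda,\sigma)$ determine $\lambda$ and $\sigma$. So we may regard the rectangle $[\mu_0,\mu_{2N}]\times[0,\sigma_0]$ as embedded in $\T_g^G$.

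For odd $i$, let $I_i$ be the closure of the component of $\{\lambda:E(\lambda,0)>0\}$ that contains $\mu_i$. By Proposition \ref{prop:family}(3), $I_i$ lies in $(\mu_{i-1},\mu_{i+1})$. For each $\lambda\in I_i$ there is a unique $\sigma(\lambda)\ge0$ with $E(\lambda,\sigma(\lambda))=0$. This function is continuous, positive in the interior of $I_i$, and zero at its endpoints. Hence
\[
 \Omega_i=\{(\lambda,0):\lambda\in I_i\}\cup\{(\lambda,\sigma(\lambda)):\lambda\in I_i\}
\]
is an embedded circle. By Lemma \ref{lem:family}, these $N$ disjoint circles lie in $\Pg^G$.

We claim that near $P(\mu_i,0)$ the set $\Pg^G$ coincides with the arc $\{P(\lambda,0)\}$. Let $P$ be a nearby polygon with $\Sigma(P)\in\Pg$. By continuity, its systolic chords are among those of $P(\mu_i,0)$. Their lifts fill, so by Lemma \ref{lem:family} the two sets of chords are equal. Define $\lambda$ by requiring the systole length of $\Sigma(P)$ to be $4s(\lambda)$. Then the left neck and all sides other than the end sides have the same lengths in $P$ as in $P(\lambda,0)$. Proposition \ref{prop:family}(4) gives $P=P(\lambda,0)$, which proves the claim.

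Thus a short open arc $U_i\subseteq\Omega_i$ around $P(\mu_i,0)$ is open in $\Pg^G$. Collapsing its complement to a point defines a continuous map $f_i:\Pg^G\to S^1$. This map has degree $\pm1$ on $\Omega_i$ and is constant on the other circles. The pullbacks of the generator of $\check H^1(S^1;\F)$ under the $N$ maps $f_i$ are therefore linearly independent.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For every $N\ge1$ and all sufficiently large $g$, we have $\dim\check H^*(\Pg;\F)>N$.
\end{theorem}

\begin{proof}
By \eqref{eq:genus}, Proposition \ref{prop:family} applies in every sufficiently large genus. The set $\Pg^G$ is nonempty, so Proposition \ref{prop:loops} gives $\dim\check H^*(\Pg^G;\F)\ge N+1$. Now apply Theorem \ref{thm:smith} to the action of the $2$-group $G$ on $\Pg$.
\end{proof}

A retract of the contractible space $\T_g$ is contractible, and a contractible space has the \v Cech cohomology of a point. So the case $N=1$ gives the following.

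\begin{corollary}\label{cor:conj}
For all sufficiently large $g$, the Thurston spine $\Pg$ is not contractible, and it is not a retract of $\T_g$.
\end{corollary}

\subsection{Teichm\"uller curves}
We recall the curve $V_h$ of \cite{GW25}. Let $n=h+1$. Let $P_x$ be the right-angled $2n$-gon whose even sides have length $x$ and whose odd sides have a common length $y$. Then
\[
 \sinh\frac x2\,\sinh\frac y2=\cos\frac\pi n .
\]
The polygon has a dihedral group of symmetries $D_n$ of order $2n$. The group $\Lambda=W\rtimes D_n$ is the reflection group of a quadrilateral with three right angles and one angle $\pi/n$. Its orientation-preserving subgroup $\Lambda^+$ has signature $(0;2,2,2,n)$. Colouring the sides by parity gives a homomorphism $W\to(\Z/2)^2$, whose kernel $\Gamma_0$ is a surface group of genus $h$. The curve $V_h$ is the image of the Teichm\"uller space of $\Lambda^+$ under restriction to $\Gamma_0$.

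\begin{theorem}\label{thm:curve}
For every $h\ge12$ there is a subgroup $\Gamma\subseteq\Gamma_0$, normal and of finite index in $\Lambda$, with the following property. If $g$ is the genus of $\Gamma$, the lift $V\subseteq\T_g$ of $V_h$ is a Teichm\"uller curve, it is the fixed set of a finite subgroup of $\Mod_g$, and $V\cap\Pg$ is not contractible.
\end{theorem}

\begin{proof}
Let $k=\lfloor n/2\rfloor$. Call the chords $[i,i+3]$ \emph{short diagonals}, and denote their length by $f$. Call the chords $[i,i+2k]$ with $i$ odd \emph{long diagonals}, and denote their length by $b$. The formulae for right-angled pentagons and trirectangles \cite[Chapter 2]{Bus92} give
\[
 \cosh f=4\cos\frac\pi n\,\cosh\frac x2\,\cosh\frac y2,\qquad
 \cosh\frac b2=\frac{\sin(k\pi/n)}{\sin(\pi/n)}\cosh\frac x2 .
\]
As $x\to\infty$ we have $y\to0$, $f\to\infty$, and
\[
 \frac b2-f\to\log\frac{\sin(k\pi/n)}{2\sin(2\pi/n)} .
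\]
For $n\ge13$ the numerator exceeds $0.99$ and the denominator is less than $0.93$. So $b/f$ tends to $2$ from above. Hence there are $x_1<x_2$ and positive even integers $m_f,m_b$ such that
\[
 m_ff<m_bb\ \text{ at }x_1,\qquad m_bb<m_ff\ \text{ at }x_2 .
\]
Choose an even $m_y$ with $m_yy>m_bb$ at $x_1$ and at $x_2$. Since $y\to0$, there is $x_3>x_2$ at which $m_bb=\min(m_ff,\,m_yy)$.

Let $\overline W$ be the Coxeter group with one generator for each side and with the following exponents. They are $2$ for adjacent sides, $m_f$ for the ends of a short diagonal, $m_b$ for the ends of a long diagonal, $m_y$ for the two neighbours of an odd side, and $\infty$ otherwise. Let $\phi:W\to\overline W$ be the natural colouring. By Proposition \ref{prop:chord}, the systolic chords are as follows.
\begin{itemize}
\item At $x_1$ they are the short diagonals. Every chord crosses one of these.
\item At $x_2$ they are the long diagonals. An even side crosses none of these.
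\item At $x_3$ they include the long diagonals, together with the short diagonals or the odd sides. A chord that crosses no odd side joins two even sides, and then it crosses a long diagonal. So every chord crosses a systolic chord.
\end{itemize}

We pass to a closed surface. All finite exponents are even, so $\ker\phi\subseteq\Gamma_0$. The exponents are $D_n$-invariant, so $\Lambda/\ker\phi=\overline W\rtimes D_n$. This group is residually finite, since $\overline W$ is finitely generated and linear. For $i=1,2,3$, only finitely many conjugacy classes in $W$ have translation length at $x_i$ at most the systole length of $\Sigma(P_{x_i})$. So there is a normal subgroup $\Gamma\subseteq\Lambda$ of finite index, with $\ker\phi\subseteq\Gamma\subseteq\Gamma_0$, that contains none of these elements except those in $\ker\phi$.

At each $x_i$ the systoles of $\Hyp/\Gamma$ are then the lifts of the chords listed above. By Lemma \ref{lem:fill}, this surface lies in $\Pg$ at $x_1$ and $x_3$, but not at $x_2$.

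The lift $V$ is the Teichm\"uller space of $\Lambda^+$, which is the fixed set of $\Lambda^+/\Gamma\subseteq\Mod_g$. It has complex dimension one, so it is a Teichm\"uller curve. The group $\Lambda/\Lambda^+$ of order $2$ acts on $V\cap\Pg$, and its fixed set in $V$ is the line $\{P_x:x>0\}$. We have just seen that this line meets $\Pg$ in a disconnected set. By Theorem \ref{thm:smith}, $V\cap\Pg$ is not contractible.
\end{proof}

\end{document}
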